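\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem*{theoremeA}{Theorem A}
\newtheorem*{theoremeB}{Theorem B}
\newtheorem*{theoremeC}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{Rq}[theo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Column paving in $\ell_1$]{Column paving in $\ell_1$:\\ a Kadison--Singer theorem for zonotopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a matrix with orthonormal rows whose columns have squared norm at most $\eps$, we split the
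columns into two blocks, each of which carries half of the $\ell_1$ norm of every vector of the row
space, up to a relative error $O(\sqrt\eps)$. This is the $\ell_1$ counterpart of the
Marcus--Spielman--Srivastava theorem. The estimate does not depend on the dimensions and is of
optimal order. It also holds when the $\ell_1$ Lewis weights are at most $\eps$.
We deduce that the corresponding zonotope can be paved into almost homothetic pieces, and we recover
the Reis--Rothvoss embedding of $n$-dimensional subspaces of $L_1$ into $\ell_1^{O(n)}$.
Finally, we discretize the $L_1$ norm of any $n$-dimensional space with a bounded orthonormal basis
using $O(n)$ points of equal weight.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a real $n\times m$ matrix with columns $v_1,\dots,v_m$. For
$\sigma\subset[m]=\{1,\dots,m\}$, write $U_\sigma$ for the submatrix formed by the columns indexed
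by $\sigma$, and put
$$
Z_\sigma=\sum_{i\in\sigma}[-v_i,v_i],\qquad
h_\sigma(\theta)=\|U_\sigma^t\theta\|_1=\sum_{i\in\sigma}|\ip{v_i}{\theta}| .
$$
The zonotope $Z_\sigma$ is the image of the cube under $U_\sigma$, and $h_\sigma$ is its support
function. We drop the index when $\sigma=[m]$. The Euclidean norm is denoted by $|\cdot|$, and $C$
stands for an absolute constant.

Column selection looks for one well-behaved block $U_\sigma$. Column paving is more demanding, since
it asks for a partition in which every block behaves well. For the Euclidean norm, the following
result goes back to Bourgain--Tzafriri \cite{BT} and Tropp \cite{Tr}. Youssef \cite{Y} obtained it in
this form from the barrier method of Batson--Spielman--Srivastava \cite{BSS}.

\begin{theoremeA}
If $U$ has $m\ge2$ unit columns and $\delta\in(0,1)$, then $[m]$ can be partitioned into at most
$C\delta^{-2}\|U\|^2\log m$ sets $\sigma$ such that the singular values of each $U_\sigma$ lie in
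$[1-\delta,1+\delta]$.
\end{theoremeA}

The main problem left open in \cite{Y} was to remove the logarithm, which is a form of the
Kadison--Singer problem. Marcus, Spielman and Srivastava \cite{MSS} solved it through Weaver's
formulation \cite{W}. Polynomial time algorithms, with other constants, are now also known
(see \cite{EJ}).

\begin{theoremeB}
If $UU^t=Id$ and $|v_i|^2\le\eps$ for all $i$, then there is $\sigma\subset[m]$ such that
$$
\Big|\,\|U_\sigma^t\theta\|_2^2-\tfrac12\|U^t\theta\|_2^2\Big|\le(\sqrt{2\eps}+\eps)\,\|U^t\theta\|_2^2
\qquad\text{for all }\theta\in\R^n .
$$
\end{theoremeB}

The same questions for the $\ell_1$ norm arise in the study of finite-dimensional subspaces of
$L_1$. After the work of Schechtman \cite{Sch} and Bourgain--Lindenstrauss--Milman \cite{BLM},
Talagrand \cite{Ta} embedded every $n$-dimensional subspace of $L_1$ into $\ell_1^N$ with $N$ of
order $n\log n$. He did so by repeatedly splitting the columns in two at random. A random splitting
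has an error of order $\sqrt{\eps\log n}$ (see also \cite{CP}), and this logarithm is already present
when $U$ consists of repeated coordinate vectors. Recently, Reis and Rothvoss \cite{RR} removed the
logarithm from the selection problem.

\begin{theoremeC}
For every $U$ and $\delta\in(0,1)$ there are weights $s_i\ge0$, at most $Cn/\delta^2$ of them
nonzero, such that
$$
(1-\delta)h(\theta)\le\sum_{i\le m}s_i|\ip{v_i}{\theta}|\le(1+\delta)h(\theta)
\qquad\text{for all }\theta\in\R^n .
$$
\end{theoremeC}

Theorem C is the $\ell_1$ analogue of the weighted sparsification theorem of \cite{BSS}. Its proof
uses partial colorings, and it produces weights rather than a partition. Our aim is to prove the
$\ell_1$ analogue of Theorem B. We state it under a hypothesis which includes that of Theorem B.

\begin{defi}\label{def-flat}
A matrix $U$ of rank $n$ is \emph{$\eps$-flat} if there are numbers $0<c_i\le\eps$ such that
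$$
v_i^tA^{-1}v_i\le c_i^2\quad\text{for all }i,\qquad\text{where }A=\sum_{j\le m}c_j^{-1}v_jv_j^t .
$$
\end{defi}

Taking $c_i=\eps$ shows that $U$ is $\eps$-flat as soon as $v_i^t(UU^t)^{-1}v_i\le\eps$ for all $i$.
This is the case under the assumptions of Theorem B. On the other hand, Lewis \cite{L} proved that
for any matrix of rank $n$ without zero columns there are $c_i>0$ giving equality in all the above
conditions. These numbers are the $\ell_1$ Lewis weights of $U$, and their sum is $n$. So $U$ is also
$\eps$-flat whenever its Lewis weights are at most $\eps$.

Our main result reads as follows.

\begin{theo}\label{main}
Let $U$ be an $\eps$-flat $n\times m$ matrix. There is $\sigma\subset[m]$ such that
$$
\Big|\,\|U_\sigma^t\theta\|_1-\tfrac12\|U^t\theta\|_1\Big|\le37\sqrt\eps\,\|U^t\theta\|_1
\qquad\text{for all }\theta\in\R^n .
$$
Equivalently, when $37\sqrt\eps\le\frac12$, both $Z_\sigma$ and $Z_{\sigma^c}$ lie between
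$(\frac12-37\sqrt\eps)Z$ and $(\frac12+37\sqrt\eps)Z$.
\end{theo}

The order $\sqrt\eps$ cannot be improved (Remark~\ref{rq-sharp}). Note also that the set given by
Theorem B need not satisfy this conclusion, even when $n=1$. Indeed, a row may have half of its
squared Euclidean norm on a few large entries, and almost all of its $\ell_1$ norm on the other
entries.

Splitting repeatedly gives a paving with an optimal order of blocks in terms of $\eps$.

\begin{theo}\label{paving}
Let $U$ be $\eps$-flat and $\delta\in(0,1]$. For every integer $1\le r\le10^{-6}\delta^2/\eps$ there
is a partition $\sigma_1,\dots,\sigma_r$ of $[m]$ such that
$$
\frac{1-\delta}{r}\,Z\subset Z_{\sigma_j}\subset\frac{1+\delta}{r}\,Z\qquad\text{for all }j\le r .
$$
\end{theo}

Theorem~\ref{paving} contains Theorem C. Because it involves no weights, it also applies to sampling
with equal weights. For example, trigonometric polynomials with an arbitrary spectrum $\Lambda$
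admit an $L_1$ Marcinkiewicz inequality with $O(|\Lambda|)$ points.

The proof does not use interlacing polynomials. It builds on the recent solution of the Koml\'os
conjecture by Guo, Fang and Lu \cite{GFL}, who obtain signs from a distribution that is almost
invariant under translations. We use the elementary version of their argument due to Karingula and
Lovett \cite{KL}, which is our Lemma~\ref{lem-KL}. The idea of testing an inclusion of zonotopes by
the nonemptiness of a Minkowski difference is taken from \cite{RR}. The new ingredients are a sorting
procedure, which adds or subtracts segments without losing mass or invariance
(Lemma~\ref{lem-sort}), and a suitable density inside an arbitrary zonotope
(Lemma~\ref{lem-density}). We do not obtain a polynomial time algorithm, and we leave open the
corresponding statement for $\ell_p$ with $1<p<2$.

Section 2 contains the proof of Theorem~\ref{main}, and Section 3 that of Theorem~\ref{paving}.
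Section 4 deals with subspaces of $L_1$, and Section 5 with sampling.

\section{Proof of Theorem~\ref{main}}

We look for signs $x_i=\pm1$ such that $\sum_i x_i|\ip{v_i}{\theta}|$ is small for every $\theta$.
For a probability density $F$ on $\R^n$, on a discrete abelian group, or on a product of the two, set
$$
\Delta(F,y)=\tfrac12\,\|F-F(\cdot-y)\|_1 .
$$
This quantity is even and subadditive in $y$. The following proposition reduces the problem to the
construction of a single density. We write $h_K$ for the support function of $K$.

\begin{prop}\label{prop-abstract}
Let $K\subset\R^n$ be compact, convex and symmetric, and let $P$ be a probability density vanishing
outside $K$. For any $v_1,\dots,v_m\in\R^n$ there are signs $x_1,\dots,x_m$ such that, for all
$\theta\in\R^n$,
$$
\Big|\sum_{i\le m}x_i|\ip{v_i}{\theta}|\Big|\le
6\,h_K(\theta)+143\sum_{i\le m}\Delta(P,v_i)\,|\ip{v_i}{\theta}| .
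$$
\end{prop}

We first convert $P$ into a distribution of coefficient vectors satisfying a one-sided version of
this estimate. We then round two independent copies of this distribution in opposite directions.
Both steps rely on the fact that sorting is an $\ell_1$ contraction. If $a^*$ and $b^*$ are the
nonincreasing rearrangements of $a,b\in\R_+^k$, then
\begin{equation}\label{eq-sort}
\sum_{l\le k}|a_l^*-b_l^*|\le\sum_{j\le k}|a_j-b_j| .
\end{equation}
To see this, note that the left side equals
$\int_0^\infty\big|\#\{j:a_j>s\}-\#\{j:b_j>s\}\big|\,ds$.

\begin{lem}\label{lem-sort}
Let $K,P,v_1,\dots,v_m$ be as in Proposition~\ref{prop-abstract}, put $\tau_i=\Delta(P,v_i)$, and let
$k\ge2$ be an integer. There is a finitely supported probability $\mu$ on $\R^m$ with the following
properties.
\begin{enumerate}
\item[(i)] Every $z$ in the support of $\mu$ satisfies
$h_K(\theta)+\sum_iz_i|\ip{v_i}{\theta}|\ge0$ for all $\theta$.
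\item[(ii)] The mean $b$ of $\mu$ satisfies $b_i\le\frac{k^2-1}{6}\,\tau_i$ for all $i$.
\item[(iii)] $\Delta(\mu,e_i)\le\frac{1+(k-1)\tau_i}{k}$ for all $i$, where $(e_i)$ is the canonical
basis of $\R^m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J=\{\frac{k+1}2-l:\ 1\le l\le k\}$. This is a symmetric set of $k$ consecutive points of
$\Gamma=\frac{k+1}{2}+\mathbb Z$. For a nonnegative integrable function $F$ on
$\R^n\times\Gamma^{t-1}$, define $S_tF$ on $\R^n\times\Gamma^t$ by
$$
(S_tF)\Big(x,z,\frac{k+1}2-l\Big)=\frac1k\times
\big(\text{the $l$-th largest of the numbers }F(x+jv_t,z),\ j\in J\big)
$$
for $1\le l\le k$. Set $S_tF=0$ when the last coordinate is not in $J$. Sorting preserves sums, so
\begin{equation}\label{eq-mass}
\sum_{s\in\Gamma}\int(S_tF)(x,z,s)\,dx=\int F(x,z)\,dx\qquad\text{for every }z\in\Gamma^{t-1}.
\end{equation}
By \eqref{eq-sort} we have $\|S_tF-S_tG\|_1\le\|F-G\|_1$. Moreover, $S_t$ commutes with translations
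in the variables $(x,z)$. Hence, for a probability density $F$,
\begin{equation}\label{eq-contract}
\Delta\big(S_tF,(y,0)\big)\le\Delta(F,y)\qquad\text{for every }y\in\R^n\times\mathbb Z^{t-1}.
\end{equation}

Put $F_0=P$, $F_t=S_tF_{t-1}$, and $\mu(z)=\int F_m(x,z)\,dx$. By \eqref{eq-mass}, $\mu$ is a
probability on $J^m$.

\smallskip
\emph{Proof of} (i). We show by induction on $t$ that $F_t(x,z_1,\dots,z_t)>0$ implies
\begin{equation}\label{eq-support}
\ip{x}{\theta}\le h_K(\theta)+\sum_{i\le t}z_i|\ip{v_i}{\theta}|\qquad\text{for all }\theta .
\end{equation}
This is clear for $t=0$. Suppose that $F_t(x,z_1,\dots,z_t)>0$ with $z_t=\frac{k+1}2-l$. Then
$F_{t-1}(x+jv_t,z_1,\dots,z_{t-1})>0$ for at least $l$ values $j\in J$. The $l$-th smallest element
of $J$ is $-z_t$, and the $l$-th largest is $z_t$. So one of these values satisfies $j\ge-z_t$, and
one satisfies $j\le z_t$. Whatever the sign of $\ip{v_t}{\theta}$, one of them therefore satisfies
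$$
j\ip{v_t}{\theta}\ge-z_t|\ip{v_t}{\theta}| .
$$
The induction hypothesis at the point $x+jv_t$ now gives \eqref{eq-support}.

If $\mu(z)>0$, then $F_m(x,z)>0$ for some $x$. Adding \eqref{eq-support} for $\theta$ and for
$-\theta$ proves (i).

\smallskip
\emph{Proof of} (ii). Fix $t$. For $j\in J$ put $f_j(x,z)=F_{t-1}(x+jv_t,z)$, and let
$f_1^*\ge\dots\ge f_k^*$ be the pointwise rearrangement of these $k$ functions. Below, integrals are
taken over $\R^n\times\Gamma^{t-1}$. By \eqref{eq-contract} we have
$\Delta(F_{t-1},(v_t,0))\le\tau_t$, and so
$$
\|f_j-f_{j'}\|_1\le2|j-j'|\,\tau_t .
$$
By \eqref{eq-mass}, the coordinate $z_t$ has the same law under $\mu$ as under $F_t$. Consequently
$$
b_t=\frac1k\int\sum_{l\le k}\Big(\frac{k+1}2-l\Big)f_l^*
=\frac1{2k}\sum_{j<j'}\|f_j-f_{j'}\|_1
\le\frac{\tau_t}{k}\sum_{j<j'}(j'-j)=\frac{k^2-1}{6}\,\tau_t .
$$

\smallskip
\emph{Proof of} (iii). The sequence $0,f_1^*,\dots,f_k^*,0$ has total variation $2f_1^*$. Thus the
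value of $\Delta(F_t,\cdot)$ at the unit shift of the last coordinate is $\frac1k\int f_1^*$. We have
$$
f_1^*\le f_{\min J}+\sum_{j,\,j+1\in J}(f_{j+1}-f_j)_+ ,
$$
and $\int(f_{j+1}-f_j)_+=\frac12\|f_{j+1}-f_j\|_1\le\tau_t$. So this value is at most
$(1+(k-1)\tau_t)/k$. By \eqref{eq-contract} it does not increase when we apply $S_{t+1},\dots,S_m$.
Nor does it increase when we integrate out $x$.
\end{proof}

The next lemma is due to Karingula and Lovett \cite{KL}. It descends from \cite{GFL} and from
Banaszczyk's transform of convex bodies \cite{Ba}. We reproduce its short proof.

\begin{lem}\label{lem-KL}
Let $\nu$ be a finitely supported probability on $\R^N$ with mean $a$. Let $w_1,\dots,w_m\in\R^N$
satisfy $\Delta(\nu,w_i)\le\frac13$ for all $i$. Then there are signs $x_i$ such that
$a+\frac16\sum_ix_iw_i$ belongs to the convex hull of the support of $\nu$.
\end{lem}

\begin{proof}
We use induction on $m$, for all $N$ at once. The case $m=0$ is trivial. Put $w=w_m/2$, and define a
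probability $\nu'$ on $\R^N\times\{0,1\}\subset\R^{N+1}$ by
$$
\nu'(y,0)=\tfrac12\max\{\nu(y+w),\nu(y-w)\},\qquad
\nu'(y,1)=\tfrac12\min\{\nu(y+w),\nu(y-w)\}.
$$
Its mean is $(a,\beta)$, where $\beta=\frac12(1-\Delta(\nu,w_m))\ge\frac13$. By \eqref{eq-sort},
$\Delta(\nu',(w_i,0))\le\Delta(\nu,w_i)$ for all $i$.

The induction hypothesis gives signs $x_1,\dots,x_{m-1}$ such that, with
$a'=a+\frac16\sum_{i<m}x_iw_i$, we can write
$$
(a',\beta)=\sum_l\lambda_l\,(y_l,t_l)
$$
as a convex combination of points of the support of $\nu'$. If $t_l=1$, both points $y_l\pm w$ lie in
the support of $\nu$, and the total weight of these indices is $\beta$. If $t_l=0$, then $y_l+s_lw$
lies in the support of $\nu$ for some sign $s_l$.

Put $\gamma=\sum_{l:\,t_l=0}\lambda_ls_l$, so that $|\gamma|\le1-\beta\le\frac23$. The convex hull of
the support of $\nu$ contains $a'+sw$ for every $s\in[\gamma-\beta,\gamma+\beta]$. This interval
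contains $\frac13$ or $-\frac13$, which gives the last sign.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-abstract}]
An index with $\tau_i=\Delta(P,v_i)>\frac1{11}$ may receive any sign, since then $143\tau_i>1$. We
may therefore assume that $\tau_i\le\frac1{11}$ for all $i$.

Let $\mu$ be given by Lemma~\ref{lem-sort} with $k=12$. Then $\Delta(\mu,e_i)\le\frac16$ and
$6b_i\le143\tau_i$. The probability $\nu=\mu\otimes\mu$ on $\R^{2m}$ has mean $(b,b)$ and satisfies
$\Delta(\nu,(e_i,-e_i))\le\frac13$. By Lemma~\ref{lem-KL}, there is $x\in\{-1,1\}^m$ such that both
$b+x/6$ and $b-x/6$ belong to the convex hull of the support of $\mu$.

The inequalities in Lemma~\ref{lem-sort}(i) are preserved by convex combinations. Hence
$$
h_K(\theta)+\sum_{i\le m}\Big(b_i\pm\frac{x_i}6\Big)|\ip{v_i}{\theta}|\ge0
$$
for all $\theta$ and both choices of the sign. This is the desired estimate.
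\end{proof}

It remains to find a density inside $Z$ that is almost invariant under translation by the columns.

\begin{lem}\label{lem-density}
Let $c_j>0$ and $u_j\in\R^n$ satisfy $|u_j|\le1$ and $\sum_jc_ju_ju_j^t=Id$. There is a probability
density $P$, vanishing outside $\sum_jc_j[-u_j,u_j]$, such that
$$
\Delta(P,y)\le\frac\pi2\,|y|\qquad\text{for all }y\in\R^n .
$$
\end{lem}

\begin{proof}
Define $\varphi:\R\to\R$ by $\varphi(0)=0$ and $\varphi'(t)=\frac2\pi\arctan\frac t\pi$. Then
$$
|\varphi'|<1,\qquad\frac1{\varphi''(t)}=\frac{\pi^2+t^2}{2},\qquad
t\varphi'(t)-\varphi(t)=\log\Big(1+\frac{t^2}{\pi^2}\Big).
$$
The function $\Phi(\theta)=\sum_jc_j\varphi(\ip{u_j}{\theta})$ is smooth and has a positive definite
Hessian. Its gradient is therefore a diffeomorphism from $\R^n$ onto an open convex set $\Omega$
\cite[Theorem 26.5]{Ro}. Since $|\varphi'|<1$, we have $\Omega\subset\sum_jc_j[-u_j,u_j]$.

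Let $\theta(x)$ be the inverse map. Note that $|\theta(x)|\to\infty$ as $x$ tends to the boundary of
$\Omega$. The Legendre transform of $\Phi$ is given on $\Omega$ by
$$
\Psi(x)=\ip{x}{\theta}-\Phi(\theta)=\sum_jc_j\log\Big(1+\frac{\ip{u_j}{\theta}^2}{\pi^2}\Big),
\qquad\theta=\theta(x).
$$
It satisfies $\nabla\Psi(x)=\theta(x)$ and $\nabla^2\Psi(x)=\big(\nabla^2\Phi(\theta(x))\big)^{-1}$.
Let $P$ be proportional to $e^{-\Psi}$ on $\Omega$ and zero elsewhere. We write $\E$ for integration
against $P$.

We first control $P$ near the boundary. We have $\ip{u_j}{\theta}^2\le|\theta|^2$ and
$\sum_jc_j\ip{u_j}{\theta}^2=|\theta|^2$. By concavity of the logarithm, it follows that
$$
\Psi(x)\ge\log\big(1+|\theta(x)|^2/\pi^2\big).
$$
Hence $|\theta|^2P$ is bounded, while $P$ and $|\nabla P|=|\theta|P$ tend to zero at the boundary of
$\Omega$. In particular, $P$ is Lipschitz on $\R^n$ and the matrix $M=\E\,\theta\theta^t$ is finite.
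Integrating by parts on the lines parallel to $y$, with no boundary terms, we get
\begin{equation}\label{eq-parts}
y^tMy=\E\,(\partial_y\Psi)^2=\E\,\partial_y^2\Psi=\E\,y^t\big(\nabla^2\Phi(\theta)\big)^{-1}y .
\end{equation}

Fix $\theta$, and put $a_j=\varphi''(\ip{u_j}{\theta})$ and $\eta=(\nabla^2\Phi(\theta))^{-1}y$. Then
$\sum_jc_ja_j\ip{u_j}{\eta}^2=\ip{y}{\eta}$. By the Cauchy--Schwarz inequality,
$$
\ip{y}{\eta}=\sum_jc_j\ip{u_j}{y}\ip{u_j}{\eta}
\le\Big(\sum_j\frac{c_j}{a_j}\ip{u_j}{y}^2\Big)^{1/2}\ip{y}{\eta}^{1/2}.
$$
Thus $\ip{y}{\eta}\le\sum_jc_j\ip{u_j}{y}^2/a_j$. Inserting this in \eqref{eq-parts} yields
$$
y^tMy\le\sum_jc_j\ip{u_j}{y}^2\,\frac{\pi^2+u_j^tMu_j}{2}\le\frac{\pi^2+\|M\|}{2}\,|y|^2 .
$$
Taking the supremum over unit vectors $y$ gives $\|M\|\le\pi^2$. Finally,
$$
\Delta(P,y)\le\frac12\int|\partial_yP|=\frac12\,\E|\ip{\theta}{y}|\le\frac\pi2\,|y| .\qedhere
$$
\end{proof}

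We now combine the two parts. We do so for an arbitrary set of columns, as this is needed in
Section 3.

\begin{prop}\label{prop-subset}
Let $U$ be $\eps$-flat, and let $I\subset[m]$ and $t>0$ satisfy $h_I\le t\,h$. There are signs
$(x_i)_{i\in I}$ such that
$$
\Big|\sum_{i\in I}x_i|\ip{v_i}{\theta}|\Big|\le74\sqrt{\eps t}\;h(\theta)
\qquad\text{for all }\theta\in\R^n .
$$
\end{prop}

\begin{proof}
The statement is invariant under linear changes of coordinates in $\R^n$. So we may assume that
$A=Id$ in Definition~\ref{def-flat}. The vectors $u_i=v_i/c_i$ then satisfy the hypotheses of
Lemma~\ref{lem-density}. Moreover, $\sum_ic_i[-u_i,u_i]=Z$ and $|v_i|\le c_i\le\eps$.

Let $P$ be the density given by that lemma, and let $s>0$. The density $P_s(x)=s^{-n}P(x/s)$ vanishes
outside $sZ$, and $\Delta(P_s,v_i)\le\frac{\pi\eps}{2s}$. Proposition~\ref{prop-abstract}, applied to
$(v_i)_{i\in I}$, gives signs for which the left side is at most
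$$
\Big(6s+\frac{143\pi\,\eps t}{2s}\Big)h(\theta).
$$
For the best choice of $s$, the factor in parentheses equals $2\sqrt{429\pi\eps t}\le74\sqrt{\eps t}$.
\end{proof}

Take $I=[m]$, $t=1$ and $\sigma=\{i:x_i=1\}$. Since
$h_\sigma(\theta)-\frac12h(\theta)=\frac12\sum_ix_i|\ip{v_i}{\theta}|$, this proves
Theorem~\ref{main}.

\begin{Rq}\label{rq-sharp}
The order $\sqrt\eps$ is optimal. Let $(e_a)$ and $(f_b)$ be the canonical bases of the two factors
of $\R^N\times\R^N$, and consider the $N^2$ vectors $e_a-f_b$ in their linear span. By symmetry, all
the numbers $v_i^t(UU^t)^{-1}v_i$ equal $(2N-1)/N^2$. So $U$ is $\eps$-flat with $\eps=2/N$.

Let $X=(x_{ab})$ be any matrix of signs. For $\theta=(s,t)$ with $s,t\in\{-1,1\}^N$ we have
$h(\theta)\le2N^2$ and
$$
\sum_{a,b}x_{ab}|s_a-t_b|=\sum_{a,b}x_{ab}-\ip{s}{Xt}.
$$
By Khintchine's inequality, $|\ip{s}{Xt}|\ge N^{3/2}/\sqrt3$ for some $s$ and $t$. After replacing
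$t$ by $-t$ if necessary, the displayed quantity has modulus at least
$N^{3/2}/\sqrt3\ge\frac15\sqrt\eps\,h(\theta)$.
\end{Rq}

\begin{Rq}
One cannot replace flatness by the condition $|\ip{v_i}{\theta}|\le\eps\,h(\theta)$ for all $i$ and
$\theta$. By Kashin's theorem \cite{Ka}, there are $2n-1$ vectors spanning $\R^n$ that satisfy this
condition with $\eps=C/\sqrt n$. In any partition into two sets, one of the sets fails to span
$\R^n$.
\end{Rq}

\begin{Rq}
The result extends to complex matrices with $UU^*=Id$ and $|v_i|^2\le\eps$. The $2m$ real functionals
$\operatorname{Re}\ip{\theta}{v_i}$ and $\operatorname{Im}\ip{\theta}{v_i}$ on
$\mathbb C^n=\R^{2n}$ form an $\eps$-flat matrix. Apply Proposition~\ref{prop-subset} with $t=1$ and
with $I$ the set of real parts. Then replace $\theta$ by $e^{\mathrm i\alpha}\theta$ and integrate,
using
\begin{equation}\label{eq-complex}
|\zeta|=\frac14\int_0^{2\pi}|\operatorname{Re}(e^{\mathrm i\alpha}\zeta)|\,d\alpha
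\qquad(\zeta\in\mathbb C).
\end{equation}
This gives Theorem~\ref{main} over $\mathbb C$, with $74$ in place of $37$.
\end{Rq}

\section{Column paving}

To allow any number of blocks, we need to split a set of columns in a prescribed proportion. We use
the binary rounding argument of Lov\'asz, Spencer and Vesztergombi \cite{LSV}.

\begin{lem}\label{lem-round}
Let $U$ be $\eps$-flat, and let $I\subset[m]$ and $t>0$ satisfy $h_I\le t\,h$. For every
$a\in[0,1]^I$ there is $\sigma\subset I$ such that
$$
\Big|h_\sigma(\theta)-\sum_{i\in I}a_i|\ip{v_i}{\theta}|\Big|\le74\sqrt{\eps t}\;h(\theta)
\qquad\text{for all }\theta\in\R^n .
$$
\end{lem}

\begin{proof}
There are finitely many subsets of $I$, so by approximation we may assume that all the $a_i$ are
multiples of $2^{-L}$ for some $L\ge1$. Let $I'$ be the set of indices for which $a_i$ is an odd
multiple of $2^{-L}$. Since $h_{I'}\le t\,h$, we can take signs $(x_i)_{i\in I'}$ from
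Proposition~\ref{prop-subset}. Replace $a_i$ by $a_i+2^{-L}x_i$ for $i\in I'$.

The new coefficients lie in $[0,1]$ and are multiples of $2^{-(L-1)}$. The sum has changed by at most
$2^{-L}\cdot74\sqrt{\eps t}\,h(\theta)$. After $L$ such steps all the coefficients belong to
$\{0,1\}$, and the errors add up to at most $74\sqrt{\eps t}\,h(\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{paving}]
We construct a binary tree of pairs $(I,q)$, where $I\subset[m]$ is a set that will eventually be
divided into $q$ blocks. The root is $([m],r)$. Let $e(I)$ be the smallest number such that
$$
\Big|h_I-\frac qr\,h\Big|\le e(I)\,\frac qr\,h .
$$
Thus $e([m])=0$.

Suppose that $q\ge2$ and $e(I)\le1$. Apply Lemma~\ref{lem-round} with $t=2q/r$ and
$a_i=\lfloor q/2\rfloor/q$, and let the children of $(I,q)$ be $(\sigma,\lfloor q/2\rfloor)$ and
$(I\setminus\sigma,\lceil q/2\rceil)$. Each child $(I',q')$ satisfies $q/3\le q'\le2q/3$ and
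$$
\Big|h_{I'}-\frac{q'}{q}\,h_I\Big|\le74\sqrt{\frac{2\eps q}{r}}\;h .
$$
It follows that $e(I')\le e(I)+74\sqrt{6\eps r/q'}$.

Along a branch, the integers $q'$ decrease by a factor of at least $3/2$ at each step. So every set
that we construct satisfies
$$
e(I)\le74\sqrt{6\eps r}\,\sum_{j\ge0}(2/3)^{j/2}\le1000\sqrt{\eps r}\le\delta .
$$
In particular, the construction continues until $q=1$. The leaves form the required partition,
because inequalities between support functions are equivalent to inclusions.
\end{proof}

No bound better than $r\le1/\eps$ is possible in general, since each block must span $\R^n$ and an
$\eps$-flat matrix may have only $n/\eps$ columns. The partition depends on $U$ alone, so it paves
all norms of operators defined on $\ell_\infty^m$ at the same time.

\begin{coro}
Let $\sigma_1,\dots,\sigma_r$ be the partition of Theorem~\ref{paving}. For every normed space
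$X=(\R^n,\|\cdot\|)$ and every $j\le r$,
$$
\frac{1-\delta}{r}\,\|U\|_{\ell_\infty\to X}\le\|U_{\sigma_j}\|_{\ell_\infty\to X}
\le\frac{1+\delta}{r}\,\|U\|_{\ell_\infty\to X}.
$$
\end{coro}

\begin{proof}
We have $\|U_\sigma\|_{\ell_\infty\to X}=\max_{y\in Z_\sigma}\|y\|$.
\end{proof}

\section{Application to the local theory of Banach spaces}

Any matrix becomes flat once its columns are subdivided, and subdividing does not change the
zonotope. In this way Theorem~\ref{paving} gives a new proof of Theorem C of Reis and Rothvoss.

\begin{proof}[Proof of Theorem C]
We may assume that $U$ has rank $n$ and no zero column. Let $c_1,\dots,c_m$ be its Lewis weights, and
choose $\eps\le\min(n/m,\,10^{-6}\delta^2)$.

Replace each $v_i$ by $k_i=\lceil c_i/\eps\rceil$ copies of $v_i/k_i$, and give each copy the weight
$c_i/k_i$. The function $h$ and the matrix $A$ of Definition~\ref{def-flat} are unchanged, and the
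new matrix is $\eps$-flat. It has at most $n/\eps+m\le2n/\eps$ columns.

Apply Theorem~\ref{paving} with $r=\lfloor10^{-6}\delta^2/\eps\rfloor$. The smallest block has at
most $2n/(\eps r)\le4\cdot10^6\,n/\delta^2$ columns. Multiplying them by $r$ gives the required
weights.
\end{proof}

A finite-dimensional subspace of $L_1$ embeds almost isometrically into some $\ell_1^m$. We thus
recover the fact that every $n$-dimensional subspace of $L_1$ is $(1+\delta)$-isomorphic to a
subspace of $\ell_1^N$ with $N\le Cn/\delta^2$.

For a subspace of $\ell_1^m$ whose Lewis weights are at most $\eps$, Theorem~\ref{paving} says more.
All the coordinates can be distributed among $\lfloor10^{-6}\delta^2/\eps\rfloor$ disjoint sets, and
the restriction to each set is a multiple of an almost isometry. No change of density is needed.

\section{Extracting sample points with equal weights}

In sampling discretization, one wants to replace an integral norm on a finite-dimensional space by a
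plain average over a few points. For the $L_2$ norm, Theorem B leads to a number of points
proportional to the dimension; see Nitzan, Olevskii and Ulanovskii \cite{NOU}. For the $L_1$ norm,
the bound obtained by random sampling has an extra factor $\log n$; see Dai, Kosov and Temlyakov
\cite{DKT}. Theorem C avoids this factor at the price of unequal weights. The paving theorem gives
equal weights and a linear number of points together.

\begin{theo}\label{sampling}
Let $f_1,\dots,f_n$ be real orthonormal functions on a probability space $(\Omega,\rho)$, and suppose
that $\sum_kf_k(\omega)^2\le Bn$ for all $\omega\in\Omega$. For every $\delta\in(0,1)$ there are
points $\omega_1,\dots,\omega_N\in\Omega$, with $N\le CBn/\delta^2$, such that every $f$ in the span
of $f_1,\dots,f_n$ satisfies
$$
(1-\delta)\|f\|_{L_1(\rho)}\le\frac1N\sum_{j\le N}|f(\omega_j)|\le(1+\delta)\|f\|_{L_1(\rho)} .
$$
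\end{theo}

\begin{proof}
Put $\eta=\delta/5$, and note that $B\ge1$. Let $\omega_1,\omega_2,\dots$ be independent points with
law $\rho$, and let $s_1,s_2,\dots$ be independent uniform signs, independent of the points. Consider
$$
v_i=\big(s_if_1(\omega_i),\dots,s_if_n(\omega_i),1\big)\in\R^{n+1}.
$$
The last coordinate will count the selected points. We have $\E\,v_iv_i^t=Id$ and $|v_i|^2\le2Bn$.

The span of the $f_k$ is finite-dimensional, so the law of large numbers holds uniformly on its unit
sphere. Hence, almost surely, for all large $m$ we have $\sum_{i\le m}v_iv_i^t\succeq\frac m2\,Id$
and
$$
(1-\eta)\|f\|_{L_1(\rho)}\le\frac1m\sum_{i\le m}|f(\omega_i)|\le(1+\eta)\|f\|_{L_1(\rho)}
$$
for all $f$ in the span. The matrix with columns $v_1,\dots,v_m$ is then $\eps$-flat with
$\eps=4Bn/m$. Take $m$ large enough that $r=\lfloor10^{-6}\eta^2/\eps\rfloor\ge1$. Let $\sigma$ be one
of the blocks given by Theorem~\ref{paving}, with $\eta$ in place of $\delta$.

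Testing the inclusions on the last basis vector shows that $N=|\sigma|$ lies between $(1-\eta)m/r$
and $(1+\eta)m/r$. In particular, $N\le CBn/\delta^2$. Testing them on vectors whose last coordinate
vanishes then gives
$$
\frac{(1-\eta)^2}{1+\eta}\,\|f\|_{L_1(\rho)}\le\frac1N\sum_{i\in\sigma}|f(\omega_i)|
\le\frac{(1+\eta)^2}{1-\eta}\,\|f\|_{L_1(\rho)} .
$$
Both constants lie in $[1-\delta,1+\delta]$.
\end{proof}

\begin{coro}
Let $\Lambda\subset\mathbb Z^d$ be finite and nonempty, and let $\delta\in(0,1)$. There are
$N\le C|\Lambda|/\delta^2$ points $\omega_1,\dots,\omega_N$ of the torus $\mathbb T^d$ such that
every complex trigonometric polynomial $f$ with frequencies in $\Lambda$ satisfies
$$
(1-\delta)\|f\|_{L_1(\mathbb T^d)}\le\frac1N\sum_{j\le N}|f(\omega_j)|
\le(1+\delta)\|f\|_{L_1(\mathbb T^d)} .
$$
Here the measure on $\mathbb T^d$ is normalized, and $C$ depends neither on $d$ nor on $\Lambda$.
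\end{coro}

\begin{proof}
The real trigonometric polynomials with frequencies in $\Lambda\cup(-\Lambda)$ form a space of
dimension at most $2|\Lambda|$. Its usual orthonormal basis satisfies the hypothesis of
Theorem~\ref{sampling} with $B=1$. This space contains $\operatorname{Re}(e^{\mathrm i\alpha}f)$ for
every $\alpha$. We conclude by integrating in $\alpha$ and using \eqref{eq-complex}.
\end{proof}

\end{document}
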